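# A proof of Duflo's conjecture on restrictions of discrete series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a discrete series representation of a real almost algebraic group $G$, with coadjoint orbit $O$, and let $H$ be an almost algebraic subgroup. We prove that $\pi|_H$ is admissible if and only if the moment map $O\to\mathfrak h^*$ is weakly proper. In that case only orbits in the image contribute, and the multiplicities are given by a Riemann–Roch formula on the reduced spaces. Neither group is assumed reductive, unimodular or connected.

## 1. Introduction

As in Ducloux [Dx], an *almost algebraic* group is a Lie group mapping, with finite central kernel, onto an open subgroup of a real linear algebraic group. A *discrete series* representation is an irreducible subrepresentation of the regular representation. A unitary representation is *admissible* if it is a direct sum of irreducibles with finite multiplicities.

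A form $\eta\in\mathfrak h^*$ is *strongly regular* if its stabilizer $\mathfrak h_\eta$ has minimal dimension and, subject to this, has a reductive factor of maximal dimension. These forms make up a dense open set $\Upsilon$. Let $p:O\to\mathfrak h^*$ be the restriction map. It is *weakly proper* if compact subsets of $p(O)\cap\Upsilon$ have compact preimage. Duflo conjectured the following (see [LOY, Conjecture 1.1]):

1. $\pi|_H$ is admissible if and only if $p$ is weakly proper.
2. In that case every constituent is attached to a strongly regular orbit in $p(O)$.
3. Its multiplicity can be expressed geometrically through the reduced space.

**Previous results.** For connected semisimple $G$ and $H$, admissibility is equivalent to properness of $p$ by Duflo–Vargas and Paradan, and Paradan proved (2) and (3); see [Pa]. Duflo and Vergne [DV] had treated compact connected $H$. Even for reductive pairs, the equivalence with weak properness is noted as missing in [LOY]. For non-reductive $H$ only special families were known. They include $AN$ in a Hermitian group and the Borel subgroup of $SU(2,1)$ [Li], mirabolic subgroups [LY], and parabolic subgroups of $\mathrm{Spin}(N,1)$ [LOY].

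Write $\sigma_{\eta,\tau}$ for the discrete series of $H$ in Duflo's parametrization, recalled below. Put $\mathrm{Mult}_\eta=\bigoplus_\tau[\pi:\sigma_{\eta,\tau}]\,\tau$.

**Theorem A.** *Duflo's conjecture holds for all almost algebraic $H\subset G$. More precisely:*

1. *The following are equivalent: $\pi|_H$ is admissible; $p$ is weakly proper; the generic coadjoint stabilizer in $\mathfrak h$ is a torus and $p$ is proper over the dense open set $\Omega\supset\Upsilon$ of §2. For reductive $H$, $\Omega=\mathfrak h^*$.*
2. *In that case every constituent is some $\sigma_{\eta,\tau}$ with $\eta\in p(O)\cap\Upsilon$.*
3. *The character of $\mathrm{Mult}_\eta$, and hence each multiplicity, is given by formula (7.1). It is a finite sum of explicit $\hat A$-operators applied to symplectic volumes of reduced spaces of fixed point sets $O^e$.*

**Theorem B.** *Let $G$ be reductive and $\pi$ any irreducible tempered representation. Let $O$ be the weighted union of regular orbits in its character formula [Dx, Theorem 10.2]. If $H$ has an open coadjoint orbit $Hf$, then*
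$$\sum_\tau \dim\tau\cdot[\pi:\sigma_{f,\tau}]=\operatorname{vol}\big(p^{-1}(f)\big)\quad\text{in }\mathbb N\cup\{\infty\}.$$
*The symplectic volume is counted with the same weights.*

The character of $\pi$ cannot in general be restricted to $H$. We use dilations inside $H$ to move the multiplicity spaces to arbitrarily high frequency. There Kirillov's formula computes their characters, up to errors that vanish in the limit. The dilation idea comes from Rodier and Mœglin–Waldspurger [MW], and the microlocal viewpoint is close to [NV]. The final deconvolution follows [DV].

### Conventions and the main results used

We write $\omega_\eta(X,Y)=\eta([X,Y])$. The Liouville measure of a symplectic manifold $M^{2n}$ is $\beta_M=(\omega/2\pi)^n/n!$. Fourier transforms are $\hat\nu(X)=\int \mathrm e^{i\xi(X)}d\nu(\xi)$. For an elliptic element $e$ acting on $V$, and small $X$ commuting with $e$, put
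$$k_{V,e}(X)=\det{}_{V^e}\Big(\frac{\sinh (X/2)}{X/2}\Big)^{1/2}\,\big|\det{}_{V/V^e}(1-e\exp X)\big|^{1/2}.$$

**(D)** [D1, D2]. Let $\eta$ be strongly regular. Let $\tau$ be a genuine irreducible unitary representation of the metaplectic double cover of $H_\eta$, with differential $i\eta$. Duflo attaches to these an irreducible representation $\sigma_{\eta,\tau}$, compatibly with Mackey's method for normal unipotent subgroups. The discrete series consists of those with $H_\eta$ compact.

**(K)** If the strongly regular orbit $O=G\lambda$ is closed, then $\pi=\sigma_{\lambda,\tau}$ is trace class. For every elliptic $e$ and for $X$ near $0$ in $\mathfrak g^e$,
$$\operatorname{tr}\pi(e\exp X)=k_{\mathfrak g,e}(X)^{-1}\int_{O^e}c_e(\xi)\,\mathrm e^{i\xi(X)}\,d\beta_{O^e}(\xi).\tag{K}$$
Here $\beta_{O^e}$ is tempered, and $c_e$ is the locally constant function
$$c_e(\xi)=|\det{}_{\mathfrak g_\xi/\mathfrak g_\xi^e}(1-e)|^{1/2}\,\gamma_\xi(\hat e)\operatorname{tr}\tau_\xi(\hat e).$$
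The factor $\gamma_\xi(\hat e)$ is the phase of the metaplectic character on $(1-e)(\mathfrak g/\mathfrak g_\xi)$. It is a power of $i$ depending only on the dimension, times the ratio of the orientations defined by the lift $\hat e$ and by $\omega_\xi$.

For reductive groups (K) is due to Rossmann and Bouaziz [Bo]; we use the form in [Dx, Theorem 10.2]. The general case is due to Khalgui and Torasso [KT]. We need it only when $G$ itself is not reductive.

## 2. The generic part of $\mathfrak h^*$

This section is a version of Duflo's theory [D2]; see also [DKT]. Call $\eta$ *toral* if $\mathfrak h_\eta$ is the Lie algebra of an algebraic torus. Assume that a toral $\eta$ exists.

### 2.1. The Mackey chain

Start from $L_0=H$ and $N_0=1$. Suppose that $N_j$ is unipotent and normal in $L_j$, that $L_j$ fixes $f_j=\eta|_{\mathfrak n_j}$, and that $\eta|_{\mathfrak l_j}$ has stabilizer $\mathfrak h_\eta+\mathfrak n_j$. Let $\mathfrak u$ be the Lie algebra of the unipotent radical of $L_j$.

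If $\mathfrak u/\ker f_j$ has a characteristic abelian ideal not contained in $\mathfrak n_j/\ker f_j$, add it to $\mathfrak n_j$ to obtain $\mathfrak n_{j+1}$. Let $L_{j+1}$ be the stabilizer of $f_{j+1}$ in $L_j$. Since $\mathfrak h_\eta$ has no nonzero nilpotent element, $\omega_\eta$ pairs $\mathfrak n_{j+1}/\mathfrak n_j$ perfectly with $\mathfrak l_j/\mathfrak l_{j+1}$. So the hypotheses persist, and:

* $L_jf_{j+1}$ is open in the affine space of extensions of $f_j$ to $\mathfrak n_{j+1}$;
* $N_{j+1}/N_j$ acts simply transitively on the extensions to $\mathfrak l_j$ of any form on $\mathfrak l_{j+1}$ that extends $f_{j+1}$.

The process stops at some $(L_\ell,N_\ell)=(B,N)$. By [Di, 4.6.2], $\mathfrak u/\ker f_\ell$ is then zero or Heisenberg with centre $\mathfrak n/\ker f_\ell$.

Write $B=R\ltimes U$ with $R$ reductive. Let $f\in\mathfrak h^*$ be an $R$-fixed extension of $f_\ell$ that vanishes on $\mathfrak r$. Extend the forms in $\mathfrak r^*=(\mathfrak b/\mathfrak u)^*$ to $\mathfrak h$ by any $R$-equivariant linear map. The group $U/N$ acts simply transitively on the extensions of $f_\ell$ to $\mathfrak u$. Descending induction with the two properties above now shows that
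$$H\times_R\mathfrak r^*\to\mathfrak h^*,\qquad (h,\mu)\mapsto h(f+\mu)\tag{2.1}$$
is a diffeomorphism onto an open set $\Omega_f$. In particular $H_{f+\mu}=R_\mu$.

Toral forms therefore contain a nonempty open set, hence a Zariski open one. They are exactly the strongly regular forms. At each step there are finitely many open orbits. Following all of them gives finitely many disjoint sets $\Omega_f$, whose union we call $\Omega$. Then $\Upsilon$ consists of the $h(f+\mu)$ with $\mu$ regular semisimple.

### 2.2. Dilations

Since $f\in\mathfrak r^\perp=\mathfrak hf$ and $R$ is reductive, some $R$-fixed element of $\mathfrak h$ sends $f$ to $f$. If $f\ne0$, the group that centralizes $R$ and preserves $\mathbb Rf$ thus acts on this line by a character with nonzero differential. It therefore contains a semi-algebraic split one-parameter group $(a_t)_{t>0}$ with
$$a_tf=tf.$$
If $f=0$, then $H=R$ and we take $a_t=1$. Because we used characteristic ideals, $a_t$ normalizes the whole chain.

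Choose complements $\mathfrak q_j$ of $\mathfrak l_{j+1}$ in $\mathfrak l_j$, and $\mathfrak w$ of $\mathfrak n$ in $\mathfrak u$. Take them inside $\ker f$ and stable under $R$ and $a_t$. Put
$$\mathfrak q=\textstyle\bigoplus\mathfrak q_j,\qquad \mathfrak m=\mathfrak q\oplus\mathfrak n\oplus\mathfrak w,\qquad \dim\mathfrak m=2n.$$
Then $\mathfrak h=\mathfrak r\oplus\mathfrak m$, and we identify $\mathfrak r^*$ with $\mathfrak m^\perp$. Thus $a_t(f+\mu)=tf+\mu$. It follows that $\omega_{f+\mu}$ and $\omega_{f+\mu/t}$ have the same Pfaffian on $\mathfrak m$. So this Pfaffian does not depend on $\mu$.

For a coadjoint orbit $O$ of $G\supset H$, put
$$M=p^{-1}(f+\mathfrak r^*),\qquad\Phi=p-f:M\to\mathfrak r^*.$$
By (2.1), $p^{-1}(\Omega_f)=H\times_RM$. At $x\in M$ the decomposition $T_xO=\mathfrak mx\oplus T_xM$ is symplectically orthogonal. Hence $M$ is a Hamiltonian $R$-manifold with moment map $\Phi$. In the coordinates $\exp(Z)x$, with $Z\in\mathfrak m$ small,
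$$d\beta_O=(1+O(|Z|))\,dZ\,d\beta_M,\tag{2.2}$$
uniformly in $x$, where $dZ$ is the Liouville measure of $(\mathfrak m,\omega_f)$. The same holds for the fixed points of an elliptic $e\in R$. We put
$$\nu_e=\Phi_*(c_e\beta_{M^e}),\qquad\nu=\nu_1.$$

### 2.3. Representations

Let $\mathcal J=R\ltimes\mathrm{Heis}(\mathfrak m,\omega_f)$, where the Heisenberg group has the circle $\mathbb T$ as centre. Let $\tilde R$ be the metaplectic cover of $R$, and $\varpi$ the Weil representation of the corresponding cover of $\mathcal J$.

The subspace $\mathfrak n$ is isotropic with orthogonal $\mathfrak n\oplus\mathfrak w$. So $\varpi$ is induced from a representation $\rho$ that factors through $\tilde R\ltimes\mathrm{Heis}(\mathfrak w)$, and it acts on $L^2(\mathfrak q)\otimes\mathcal H_\rho$. Define $\rho_t$ on $\tilde R\ltimes U$ as follows. The group $\tilde R$ acts by $\rho$, the group $N$ by $\mathrm e^{itf}$, and $\exp Z$ by $\rho(\exp t^{1/2}Z)$ for $Z\in\mathfrak w$.

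Given a unitary representation $\pi$ of $H$, successively restrict the spectrum of $N_{j+1}$ to the open orbit $L_jf_{j+1}$. By the theorems of Mackey and Stone–von Neumann, the resulting summand of $\pi$ is
$$\operatorname{Ind}_B^H(\rho_1\otimes\pi_f)\cong\operatorname{Ind}_B^H(\rho_t\otimes\pi_f)\tag{2.3}$$
for a genuine unitary representation $\pi_f$ of $\tilde R$, which has the same commutant. The isomorphism is given by $a_t$. By (D), $\sigma_{f+\mu,\tau}$ corresponds to the representation $\sigma_{\mu,\tau}$ of $\tilde R$. The covers are matched through $\mathfrak h/\mathfrak r_\mu=\mathfrak m\oplus\mathfrak r/\mathfrak r_\mu$.

Suppose that $\pi$ is contained in a multiple of $L^2(H)$, as is the restriction of a discrete series representation of $G$. Then at each step the spectral measure is absolutely continuous, and the open orbits have full measure. So *$\pi$ is the sum of the finitely many summands (2.3), and each $\pi_f$ is contained in a multiple of $L^2(\tilde R)$.*

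## 3. Volume and properness

In Lemmas 3.1–3.3, $O=G\lambda$ has compact stabilizer with abelian Lie algebra. In particular $H$ acts properly on $O$.

**Lemma 3.1.** *The set $p^{-1}(\Upsilon)$ has full measure in $O$.*

*Proof.* The set is semi-algebraic, so it suffices to prove that it is dense. Let $\xi$ be a point of principal orbit type for $H$. Put $T_1=H_\xi^0$ and $\mathfrak z=\mathfrak h^{T_1}$.

The torus $T_1$ acts trivially on $\mathfrak g_\xi$ and on the slice $\mathfrak g/(\mathfrak h+\mathfrak g_\xi)$. So $[\mathfrak t_1,\mathfrak h]=[\mathfrak t_1,\mathfrak g]$, and $\omega_\xi$ is nondegenerate on this space. Consequently $\mathfrak h_\eta=\mathfrak z_\eta$ for $\eta\in\mathfrak z^*$ near $p\xi$, and the $H$-orbits of such $\eta$ fill an open set. There are therefore strongly regular $\eta\in\mathfrak z^*$ arbitrarily near $p\xi$.

Since $\mathfrak t_1$ is a central torus in $\mathfrak z$, characters of $\mathfrak z$ restrict onto $\mathfrak t_1^*$. Adding a small character does not change $\mathfrak z_\eta$, so we can arrange that $\eta\in p\xi+\mathfrak t_1^\perp$. Finally, $p:O^{T_1}\to p\xi+\mathfrak t_1^\perp$ is a submersion at $\xi$. ∎

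**Lemma 3.2.** *If $p_*\beta_O$ is locally finite on an open set $\mathcal U\subset\mathfrak h^*$, then $p$ is proper over $\mathcal U$.*

*Proof.* Otherwise there is a sequence tending to infinity in $O$ whose image converges in $\mathcal U$. Let $g\lambda$ be a term of it. The constants below do not depend on the term.

Put $L=\operatorname{Ad}(g^{-1})|_{\mathfrak h}$. Choose an orthonormal basis $X_i$ of $\mathfrak h$ such that the $LX_i$ are orthogonal, with lengths $s_i$. Put $\Pi=\prod(1+s_i^2)^{1/2}$.

In a faithful algebraic representation, the spectral radius of $LX$ is $O(|X|)$. On the other hand, the spectral radius is bounded below near the unit sphere of $\mathfrak g_\lambda$. So for a large constant $s$, the span of the $LX_i$ with $s_i>s$ makes an angle at least $c>0$ with $\mathfrak g_\lambda$. Since $T_\lambda O=\mathfrak g_\lambda^\perp$, the corresponding linear functions $LX_i/s_i$ are part of a coordinate system on $O$ at $\lambda$, with uniform bounds. Hence, for fixed small $\delta$, the set
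$$P=\{\xi\in O:\ \operatorname{dist}(\xi,\lambda)<\delta,\ |\langle\xi-\lambda,LX_i\rangle|<\delta\ \text{ for all } i\}$$
has volume at least $c/\Pi$. Moreover $p(gP)$ lies within $O(\delta)$ of $p(g\lambda)$.

Fix a small semi-algebraic neighbourhood $\mathcal B$ of $1$ in $H$. For each $\xi$, the set $\{h\in\mathcal B:h^{-1}\xi\in gP\}$ lies in a left translate of
$$\Sigma=\{h\in\mathcal B^{-1}\mathcal B:\ g^{-1}hg\in\mathcal C\},$$
where $\mathcal C\subset G$ is a fixed compact semi-algebraic set. The graph $\{(h,g^{-1}hg):h\in\Sigma\}$ is semi-algebraic of bounded complexity and lies in a fixed compact set. By the Cauchy–Crofton formula its Riemannian volume is bounded. For left invariant metrics that volume is $\Pi\cdot\operatorname{Haar}(\Sigma)$. Fubini's theorem now gives
$$\beta_O(\mathcal BgP)\ge\operatorname{Haar}(\mathcal B)\,\beta_O(P)/\operatorname{Haar}(\Sigma)\ge c'>0.$$
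The sets $\mathcal BgP$ leave every compact subset of $O$, and eventually map into one compact subset of $\mathcal U$. This contradicts local finiteness. ∎

**Lemma 3.3.** *If $p$ is weakly proper, then toral forms exist and every $\nu$ is locally finite.*

*Proof.* For $\eta\in p(O)\cap\Upsilon$, the group $H_\eta$ acts properly on a nonempty compact fibre, so it is compact. Its Lie algebra is abelian because $\eta$ is regular. By Lemma 3.1, toral forms exist and $\nu$ is carried by regular elliptic $R^0$-orbits $\mathfrak o$.

Thus $\nu=\int\beta_{\mathfrak o}\,dm(\mathfrak o)$. Up to a constant, $m$ is the image of the Liouville measure of the cross-section $\Phi^{-1}(\mathfrak t^*_{\rm reg})$, where $\mathfrak t$ is a compact Cartan subalgebra.

The cross-section has finitely many components. Each maps properly onto its image, and generically submersively into an affine subspace of $\mathfrak t^*$. Outside a semi-algebraic set of smaller dimension, whose preimage is null, the map is a proper submersion over finitely many connected open sets. On each of these the density is a polynomial, by the Duistermaat–Heckman theorem. So $m$ has polynomial growth.

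A given ball has uniformly bounded $\beta_{\mathfrak o}$-measure [Va, p. 40], and the orbits that meet it have bounded parameters. Hence $\nu$ is locally finite. ∎

**Lemma 3.4.** *Let $u,v\ge1$ be semi-algebraic functions on a semi-algebraic manifold with a semi-algebraic density. For all large $C$ and all $T,r\geq1$,*
$$\operatorname{vol}\{u\le T,\ v\le r\}\le Cr^C\operatorname{vol}\{u\le CT,\ v\le C\}.$$

*Proof.* By resolution of singularities, the manifold is covered up to a null set by finitely many cubes $(0,1)^d$ on which $u$, $v$ and the density are monomials, up to factors bounded above and below. In logarithmic coordinates $y\in\mathbb R_+^d$ they become $\mathrm e^{a\cdot y}$, $\mathrm e^{b\cdot y}$ and $\mathrm e^{c\cdot y}dy$. Here $a_i,b_i\ge0$, since $u,v\ge 1$.

On $\{v\le r\}$, the coordinates with $b_i>0$ are $O(1+\log r)$. Replace their range by $[0,1]$. This loses a factor of at most $Cr^C$ in the integral, makes $v$ bounded, and increases $u$ by at most a bounded factor. ∎

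Taking $u=1$ shows that $\Phi_*\beta_{M^e}$ is tempered whenever it is locally finite.

## 4. Test functions that isolate $\pi_f$

Fix small balls $Q_j\subset\mathfrak q_j$ around $0$, and put $Q=\prod Q_j$. Use $\exp x_0\cdots\exp x_{\ell-1}$ as a chart on $H/B$. Sections of (2.3) supported in this chart give an isometry
$$I_t:L^2(Q)\otimes\mathcal H_\rho\otimes\pi_f\to\pi.$$
Let $\mathcal D$ be the set of tensors $c=c_0\otimes\dots\otimes c_\ell$, with $c_j\in C_c^\infty(Q_j)$ for $j<\ell$ and $c_\ell$ a Schwartz vector of $\rho$. Throughout, $\kappa$ denotes a genuine function in $C_c^\infty(\tilde R)$. A Schwartz function on $H$ is one whose invariant derivatives all decay faster than any power of an algebraic norm. The next lemma is in the spirit of [dC].

**Lemma 4.1.** *For $c,c'\in\mathcal D$ and $t\ge1$ there is a Schwartz function $\varphi_t(c,c',\kappa)$ on $H$ such that, in every unitary representation,*
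$$\pi(\varphi_t(c,c',\kappa))=I_t\big(|c\rangle\langle c'|\otimes\pi_f(\kappa)\big)I_t^*.$$
*Each of its seminorms is bounded by a power of $t$ times seminorms of $c,c',\kappa$.*

*Proof.* We construct the analogous functions $\varphi^j$ on $L_j$ by descending induction. They transform under $N_j$ by $\mathrm e^{-itf}$ and are integrated over $L_j/N_j$. On $B$, the orthogonality relations of the Heisenberg group let us take
$$\varphi^\ell(\exp Z\,r)=t^{\dim\mathfrak w/2}\,\kappa(\tilde r)\,\overline{\langle\rho_t(\exp Z\,\tilde r)c_\ell',c_\ell\rangle}.$$
For the inductive step put
$$\varphi^j(l)=t^{\dim\mathfrak q_j}\int_{Q_j}c_j(x)\,\overline{c_j'(y)}\,\varphi^{j+1}(l')\,J(x,y,l')\,dx.\tag{4.1}$$
Here $y\in Q_j$ and $l'\in L_{j+1}$ are defined by $l=\exp(x)\,l'\exp(-y)$. The integrand is zero if there is no such $y$. The factor $J$ is specified below.

Replacing $l$ by $\exp(X)l$, with $X\in\mathfrak n_{j+1}$, multiplies the integrand by $\mathrm e^{-it\langle\exp(x)f_{j+1},X\rangle}$. The map $x\mapsto\exp(x)f_{j+1}$ is a chart on an affine space. So (4.1) is an ordinary Fourier transform in $X$ modulo $\mathfrak n_j$.

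In $\pi(\varphi^j)$, integrate over $X$ first. Fourier inversion gives a function of the spectrum of $N_{j+1}$, supported in the open orbit. The remaining integral over $L_j/N_{j+1}$ becomes an integral over $y$ and $l'\in L_{j+1}/N_{j+1}$. Choose $J$ to cancel the Jacobians and modular factors. It is a positive smooth function of $(x,y)$ times a positive character of $l'$, and is independent of $t$. The resulting kernel is $c_j(x)\overline{c_j'(y)}$ times the operator defined by $\varphi^{j+1}$, as required.

For the estimates, choose representatives $l$ of $L_j/N_{j+1}$ whose norm is polynomially bounded by the norm in the quotient. Derivatives of $y$ and $l'$ grow polynomially in $l$, while $\varphi^{j+1}$ decays rapidly. Integration by parts in $x$ gives the decay in $X$. Each derivative costs at most a power of $t$. ∎

Fix a unit vector $c\in\mathcal D$. Put $c^t(x)=t^{\dim\mathfrak q/4}c(t^{1/2}x)$, and
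$$E_tv=I_t(c^t\otimes v),\qquad\varphi_t=\varphi_t(c^t,c^t,\kappa).$$
Then $E_t:\pi_f\to\pi$ is an isometry, and
$$\pi(\varphi_t)=E_t\,\pi_f(\kappa)\,E_t^*.\tag{4.2}$$

**Lemma 4.2.** *Up to a function whose Schwartz seminorms are $O(t^{-\infty})$, $\varphi_t$ is supported within $O(t^{-2/5})$ of the image of $\operatorname{supp}\kappa$. There, for $Z\in\mathfrak m$ and $r\in R$,*
$$\varphi_t(\exp Z\,r)=t^n\mathrm e^{-itf(Z)}F_t(t^{1/2}Z,r).$$
*The functions $F_t$ converge in Schwartz space to*
$$F(Z,r)=\kappa(\tilde r)\,\overline{\langle\varpi(\exp Z\,\tilde r)c,c\rangle}.$$

*Proof.* The form $f$ vanishes on $\mathfrak r$ and on $[\mathfrak r,\mathfrak h]$. So if the $Z_i$ are small and $\exp Z_1\cdots\exp Z_k=\exp Z\,r$, the Campbell–Hausdorff formula gives
$$f(Z)=\sum f(Z_i)+\tfrac12\sum_{i<j}\omega_f(Z_i,Z_j)+O(\max|Z_i|^3).$$
Hence, in the coordinates
$$(Z,r,z)\mapsto\big(\exp(t^{-1/2}Z)\,r,\ z\,\mathrm e^{-it^{1/2}f(Z)}\big),\tag{4.3}$$
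the group law of $H\times\mathbb T$ converges to that of $\mathcal J$. For $r$ in a compact set and $|Z|=O(t^{1/10})$, the errors are $O(t^{-1/5})$ with all derivatives. The same then holds for exponentials, and for local decompositions such as $l=\exp(x)l'\exp(-y)$. These substitutions therefore preserve convergence in Schwartz space.

Cutting off a bounded family of Schwartz functions at $|Z|=t^{1/10}$ costs $O(t^{-\infty})$. By the estimates for (4.1), such errors remain $O(t^{-\infty})$ at later steps.

We prove the corresponding assertion for each $\varphi^j$. It is clear for $j=\ell$. Assume it for $j+1$. By the support conditions, $\varphi^j$ lives modulo $N_j$ on elements $\exp X\exp Z\,r$. Here $X$ runs over a complement of $\mathfrak n_j$ in $\mathfrak n_{j+1}$, and $Z=O(t^{-2/5})$ lies in a complement of $\mathfrak n_{j+1}$ in $\mathfrak l_j\cap\mathfrak m$.

Rescale $x$, $X$ and $Z$ by $t^{1/2}$. Then (4.1) is the required power of $t$, times the linear phase, times a Fourier transform in the variable $t^{1/2}(\exp(x)f_{j+1}-f_{j+1})$. The function being transformed converges in Schwartz space. So does its transform, and we may cut off in $X$ as well.

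The limit of (4.1) is the same formula for the chain $R\ltimes\mathrm{Heis}(\mathfrak l_j\cap\mathfrak m)$ in $\mathcal J$. So the limit function acts on $\varpi\otimes\tau$ as $|c\rangle\langle c|\otimes\tau(\kappa)$ for every genuine $\tau$. By the orthogonality relations, it equals $F$. ∎

The next lemma is the main use of the dilations.

**Lemma 4.3.** *Let $\pi$ be a unitary representation of $G\supset H$. There is a number $d$ with the following property. For $v$ in a dense subspace of $\pi_f$, there are smooth vectors $u_t$ with $\|u_t-E_tv\|\to0$ and $\|\pi(X)u_t\|=O(t^d)$ for all $X\in\mathfrak g$.*

*Proof.* We have $\pi(a_t)I_1(c'\otimes v)=I_t(\mathcal U_tc'\otimes v)$ whenever $c'$ and $\mathcal U_tc'$ are supported in $Q$. Here $\mathcal U_t$ is the unitary linear substitution defined by $a_t$ on $\mathfrak q$, tensored with the metaplectic operator of $t^{1/2}\operatorname{Ad}(a_t)|_{\mathfrak w}$. It has polynomial growth on Schwartz space.

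Let $c_t'\in\mathcal D$ be an approximate identity on $\mathfrak q$ of width $t^{-d_0}$, tensored with a fixed $c_\ell'$. For $d_0$ large, the support condition holds. For a $G$-smooth vector $u$, put
$$u_t=\pi\big(\varphi_t(c^t,\mathcal U_tc_t',\kappa)\big)\pi(a_t)u=E_t\,\pi_f(\kappa)\,\langle c_t'|I_1^*u\rangle .$$
Lemma 4.1 gives the polynomial bound, with an exponent independent of $u$, $\kappa$ and $c_\ell'$.

The component of $u$ in (2.3) is a continuous section, by Sobolev's lemma. So $\|u_t-E_tv\|\to0$ for $v=\pi_f(\kappa)\langle c_\ell'|u(1)\rangle$. These sections form a dense $H$-stable space, so their values at $1$ are dense in $\mathcal H_\rho\otimes\pi_f$. Hence the vectors $v$ span a dense subspace. ∎

## 5. The character of $\pi_f$

**Theorem 5.1.** *Let $\pi$ be a trace class unitary representation of $G$. Suppose that (K) holds at $e=1$ for a finite union $O$ of tempered orbits, with positive weights $c_1$.*

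*(a) If $\pi_f$ is admissible for a maximal compact subgroup of $\tilde R$, then $\nu$ is locally finite.*

*(b) If $\nu$ is locally finite, then $\pi_f$ is trace class. Suppose in addition that (K) holds at an elliptic $e\in R$ and that $\Phi_*\beta_{M^e}$ is locally finite. Then, near $0$ in $\mathfrak r^e$,*
$$\gamma_f(\tilde e)\,k_{\mathfrak r,e}(X)\,k_{\mathfrak g/\mathfrak h,e}(X)\,\operatorname{tr}\pi_f(\tilde e\exp X)=\hat\nu_e(X).\tag{5.1}$$

*Proof.* **Step 1: regularization.** Put $\varepsilon=t^{-d'}$, where $d'>d$ is an integer so large that $\varepsilon a_t\to0$ on $\mathfrak g^*$. For $\psi\in C_c^\infty(\mathfrak g)$, let $\psi_\varepsilon$ be the image of $\psi(Y)dY$ under $Y\mapsto\exp\varepsilon Y$. Put
$$A_t=\pi(\psi_\varepsilon)^*\pi(\psi_\varepsilon),\qquad\Gamma_t=E_t^*A_tE_t.$$
Then $0\le\Gamma_t\le\|\psi\|_1^2$, and $\operatorname{tr}A_t$ grows at most polynomially. By (4.2),
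$$\Lambda_t(\kappa):=\operatorname{tr}(\pi_f(\kappa)\Gamma_t)=\operatorname{tr}(\pi(\varphi_t)A_t).$$
The error term in Lemma 4.2 contributes $O(t^{-\infty})$ to this trace, so we discard it.

**Step 2: asymptotics of $\Lambda_t$.** Let $\kappa$ be supported over a small neighbourhood of $e$. Use the chart
$$(W,X)\mapsto\exp W\;e\exp X\,\exp(-W),\qquad W\in(1-e)\mathfrak g,\ X\in\mathfrak g^e.$$
In this chart $H$ and $R$ are linear subspaces, and the character of $\pi$ does not depend on $W$.

The measure $\psi_\varepsilon^**\psi_\varepsilon$ is the image of $\vartheta_\varepsilon(Y)dY$, where $\vartheta_\varepsilon\to\vartheta_0=\psi^**\psi$ in $C_c^\infty(\mathfrak g)$. Formula (K) gives, up to $O(t^{-\infty})$,
$$\Lambda_t(\kappa)=\int_{O^e}c_e(\xi)\int_H\varphi_t(h)\,\mathrm e^{i\langle p\xi,X(h)\rangle}\,b_\varepsilon(h,\varepsilon\xi)\,dh\;d\beta_{O^e}(\xi),\tag{5.2}$$
where
$$b_\varepsilon(h,\zeta)=\int\vartheta_\varepsilon(Y)\,k_{\mathfrak g,e}\big(X(h\exp\varepsilon Y)\big)^{-1}\mathrm e^{i\langle\zeta,\,X(h\exp\varepsilon Y)-X(h)\rangle/\varepsilon}\,dY.$$
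Since $X(\cdot)$ is a submersion, $b_\varepsilon$ converges to a limit $b_0$ as a function smooth in $h$ and Schwartz in $\zeta\in\mathfrak g^{e*}$. Also $b_0(h,0)=k_{\mathfrak g,e}(X(h))^{-1}\int\vartheta_0$.

By (4.3), Lemma 4.2 remains valid in this chart, with phase $\mathrm e^{-itf(X)}$ and with the $\mathfrak m$-components of $W$ and $X$ rescaled. Write $p\xi=\eta_{\mathfrak r}+\eta_{\mathfrak m}$. Integration by parts bounds the inner integral in (5.2) by
$$C_k\big(1+|\eta_{\mathfrak r}|+t^{-1/2}|\eta_{\mathfrak m}-tf|+\varepsilon|\xi|\big)^{-k}\quad\text{for every }k.\tag{5.3}$$
The measure $\beta_{O^e}$ is tempered and $\varepsilon$ is a fixed power of $t$. So for fixed small $\delta$, the region $|p\xi-tf|\ge\delta t$ contributes $O(t^{-\infty})$.

In the remaining region write $\xi=\exp(t^{-1/2}Z)a_tx$, with $Z\in\mathfrak m^e$ and $x\in M^e$. Put $\mu=\Phi(x)$. Then $c_e(\xi)=c_e(x)$. As in (2.2), the measure is $(1+O(t^{-1/2}|Z|))\,dZ\,d\beta_{M^e}$. Furthermore,
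$$t^{-1/2}|\eta_{\mathfrak m}-tf|\asymp|Z|,\qquad\eta_{\mathfrak r}=\mu+O(|Z|^2).$$
So (5.3) gives uniform rapid decay in $(Z,\mu,\varepsilon a_tx)$. Integrating over $Z$, we obtain
$$\Lambda_t(\kappa)=\int_{M^e}\Psi_t\big(\Phi(x),\varepsilon a_tx\big)\,c_e\,d\beta_{M^e}+O(t^{-\infty}),\tag{5.4}$$
with functions $\Psi_t$ that are uniformly rapidly decreasing.

We compute their limit. For $X=X_{\mathfrak r}+t^{-1/2}X_{\mathfrak m}$, the phase $\langle p\xi-tf,X\rangle$ tends to $\mu(X_{\mathfrak r})+q(Z,X)$, where
$$q(Z,X)=-\omega_f(Z,X_{\mathfrak m})+\tfrac12\omega_f(Z,[Z,X_{\mathfrak r}]).$$
Mehler's formula for the character of the Weil representation reads
$$\operatorname{tr}\varpi\big(\tilde e\exp(X_{\mathfrak r}+X_{\mathfrak m})\big)=\gamma_f(\tilde e)\,k_{\mathfrak m,e}(X_{\mathfrak r})^{-1}\int_{\mathfrak m^e}\mathrm e^{iq(Z,X)}dZ .$$
Also $\int_{\mathfrak m} F(Z,r)\varpi(\exp Z\,\tilde r)\,dZ=\kappa(\tilde r)|c\rangle\langle c|$, which has trace $\kappa(\tilde r)$. Therefore $\Psi_t$ converges locally uniformly to
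$$\Psi(\mu,\zeta)=\gamma_f(\tilde e)^{-1}\int_R\kappa(\tilde r)\,k_{\mathfrak m,e}(X(r))\,\mathrm e^{i\mu(X(r))}\,b_0(r,\zeta)\,dr,\tag{5.5}$$
where $\tilde r$ is the lift near $\tilde e$.

**Step 3: proof of (b).** Take $\psi\ge0$ with integral $1$. For the vectors of Lemma 4.3, $\|\pi(\psi_\varepsilon)u_t-u_t\|=O(\varepsilon t^d)\to0$, and likewise for the adjoint. Hence $\Gamma_t\to1$ strongly.

By Lemma 3.4, $\nu$ is tempered. So (5.4) at $e=1$ shows that $\Lambda_t(\kappa^**\kappa)$ is bounded when $\kappa$ has small support. By Fatou's lemma, $\pi_f(\kappa)$ is Hilbert–Schmidt. Translation and a partition of unity extend this to all $\kappa$. The Dixmier–Malliavin theorem then shows that $\pi_f$ is trace class.

It follows that $\Lambda_t(\kappa)\to\operatorname{tr}\pi_f(\kappa)$. On the other hand, dominated convergence in (5.4) gives the limit $\int\Psi(\mu,0)\,d\nu_e(\mu)$. Since $k_{\mathfrak g,e}=k_{\mathfrak r,e}k_{\mathfrak m,e}k_{\mathfrak g/\mathfrak h,e}$, this is (5.1).

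**Step 4: proof of (a).** Take $e=1$, and suppose that $\nu$ is not locally finite. Let $m_T$ be the image of $c_1\beta_M\otimes dt/t$ on $M\times[1,T]$ under $(x,t)\mapsto(\Phi(x),\varepsilon a_tx)$. Let $V(T)$ be its mass in a fixed large closed ball.

Since $\varepsilon a_tx\to0$, Fatou's lemma gives $V(T)/\log T\to\infty$. By (2.2), $\beta_M$ is tempered, so $V$ has polynomial growth. Thus, for any given $C$, the ratio $V(CT)/V(T)$ is bounded along some sequence $T\to\infty$. Lemma 3.4 shows that along such a sequence the measures $m_T/V(T)$ have uniformly polynomial growth. A subsequence converges to a nonzero positive tempered measure $m_\infty$ on $\mathfrak r^*\times\mathfrak g^*$. By (5.4), for every $\psi$,
$$\Lambda_\infty(\kappa):=\lim\frac1{V(T)}\int_1^T\Lambda_t(\kappa)\frac{dt}t=\int\Psi\,dm_\infty .$$

Let $X_i$ be an orthonormal basis of the maximal compact subalgebra of $\mathfrak r$. Let $P_s$ be the spectral projection of $-\sum\pi_f(X_i)^2$ onto $[0,s]$. By hypothesis it has finite rank. With $\kappa_i=X_i*\kappa$,
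$$\Lambda_t(\kappa^**\kappa)=\|\pi_f(\kappa)\Gamma_t^{1/2}\|_{HS}^2\le C\operatorname{rank}P_s+s^{-1}\sum_i\Lambda_t(\kappa_i^**\kappa_i).$$
Average over $t$ as above, pass to the limit, and then let $s\to\infty$. This gives $\Lambda_\infty(\kappa^**\kappa)=0$ for every $\psi$.

Up to a smooth nonvanishing factor that we absorb into $\kappa$, formula (5.5) now reads
$$\Psi(\mu,\zeta)=\iint\kappa(\exp X)\,\vartheta_0(Y)\,\mathrm e^{i\mu(X)+i\zeta(\Theta_XY)}\,dX\,dY.$$
Here $\Theta_X\in GL(\mathfrak g)$ is the differential at $0$ of $Y\mapsto\log(\exp X\exp Y)$. By polarization, convolution squares span dense spaces of test functions near the origin, in each of the two variables. So $\hat m_\infty$ vanishes near $0$. This is impossible for a nonzero positive measure: test against a function of small support with strictly positive Fourier transform. ∎

**Proof of Theorem B.** Here $R$ is finite, and the left side is $\dim\pi_f$. The hypotheses of Theorem 5.1 hold by [Dx, Proposition 2.6 and Theorem 10.2]. If $\dim\pi_f$ is finite, then the volume is finite by (a). If the volume is finite, then (5.1) at $e=1$ gives equality. ∎

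## 6. Proof of Theorem A(1)

For reductive $G$ the orbit $O$ is closed, and (K) applies. In general it need not be closed, and we first enlarge $G$.

Apply §2 to $G$ and $\lambda$, obtaining $f'$, $R'$ and $B'$. Over $\mathbb C$, the map (2.1) is an open embedding of an affine variety in $\mathfrak g^*_{\mathbb C}$. Its complement is therefore an invariant hypersurface, or is empty. Semisimple orbits are closed in $\mathfrak r'^*$. So there is a real polynomial $P\ge0$, semi-invariant under a positive character $\chi$, such that $O$ is closed in $\{P\ne0\}$.

Put $G^+=G\ltimes_\chi\mathbb R$. In the coadjoint action, $\mathbb R$ translates $\xi\in\mathfrak g^*$ along $d\chi$. Translation along $d\chi$ is also the Hamiltonian flow of $\log P$, so it preserves $O$. Hence
$$O^+=\{(\xi,1/P(\xi)):\xi\in O\}$$
is a closed coadjoint orbit of $G^+$, isomorphic to $O$ as a Hamiltonian $G$-space. Its stabilizer is an extension of $\mathbb R$ by $G_\lambda$. Nearby orbits have the same form, so $O^+$ is strongly regular.

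The character $\chi$ is trivial on $B'$, because $R'$ fixes $f'$ and $P(f')\neq0$. So the same Mackey chain leads from $G^+$ to $B'\times\mathbb R$. By (D), the representation attached to $O^+$ and the parameter $\tau$ of $\pi$ is induced from $B'\times\mathbb R$, and its restriction to $G$ is $\pi$. Thus Theorem 5.1 applies to $\pi|_H$. Compact subgroups act trivially on the added line, so it does not affect the formula in §7.

Suppose that $\pi|_H$ is admissible. Then $H$ has discrete series, so toral forms exist. By §2.3, each $\pi_f$ is a sum of discrete series of $\tilde R$ with finite multiplicities. By Harish-Chandra, a given type of a maximal compact subgroup occurs in only finitely many discrete series. So Theorem 5.1(a) applies, and $\nu$ is locally finite. By (2.2) and Lemma 3.2, $p$ is proper over $\Omega$.

Properness over $\Omega$ implies weak properness, since $\Upsilon\subset\Omega$.

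If $p$ is weakly proper, then each $\pi_f$ is trace class, by Lemma 3.3 and Theorem 5.1(b). In particular it is admissible. By §2.3, so is $\pi|_H$. ∎

## 7. The multiplicities

Assume that $\pi|_H$ is admissible, so that $\Phi$ is proper. Let $\eta=f+\mu_0$ be the parameter of a discrete series representation of $H$, and put $\mathfrak t=\mathfrak h_\eta$. Fix $\hat e_0$ in the double cover of $H_\eta$. Put $\mathfrak s=\mathfrak t^{e_0}$ and $S=\exp\mathfrak s$. For $e\in e_0S$, choose $Y_e\in\mathfrak s$ with $e=e_0\exp Y_e$, and put $\hat e=\hat e_0\exp Y_e$. Then $\mathfrak s$ is a compact Cartan subalgebra of $\mathfrak r^e$, and $\mu_0\in\mathfrak s^*$.

Modulo its $S$-fixed part, $\mathfrak g/\mathfrak h$ is a sum of planes on which $e\exp Y$ rotates by angles $\theta_j(e)+\alpha_j(Y)$, with $\theta_j(e)\in[0,2\pi)$. Orient the planes so that the weights $\alpha_j$ lie in an open half-space. The restriction of $k_{\mathfrak g/\mathfrak h,e}$ to $\mathfrak s$ extends to the entire function
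$$\Delta_e(Y)=\text{const}\cdot\prod_{\theta_j(e)=0}\frac{2\sin(\alpha_j(Y)/2)}{\alpha_j(Y)}\prod_{\theta_j(e)\ne0}2\sin\frac{\theta_j(e)+\alpha_j(Y)}2 .$$

We use the following notation.

* $\mathcal E\subset\mathfrak s^*$ is the span of the $\alpha_j$, and $\mathcal L$ is the lattice of weights of $S$ lying in $\mathcal E$.
* $\mathcal V$ is the finite set of $e\in e_0S$, modulo $\exp\mathcal E^\perp$, for which the $\alpha_j$ with $\theta_j(e)=0$ span $\mathcal E$.
* Near $\mu_0$, push forward the Liouville measure of the cross-section $M^e\cap\Phi^{-1}(\mathfrak s^*)$, weighted by $c_e$. Let $\operatorname{vol}_e$ be its density on $\mu_0+\mathcal E$, for the Lebesgue measure normalized by $\mathcal L$. By Duistermaat–Heckman, for generic $\mu$, $\operatorname{vol}_e(\mu)$ is the $c_e$-weighted symplectic volume of the reduced space $p^{-1}(f+\mu)^e/S$.
* $C(\hat e)=|\det_{\mathfrak t/\mathfrak s}(1-e)|^{1/2}\gamma_\eta(\hat e)$.
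* Fix a generic $v\in\mathcal E$. For a piecewise polynomial $h$, the symbol $(Dh)(x+0v)$ means: apply $D$ to the polynomial that gives $h$ near $x+sv$ for small $s>0$, and evaluate at $x$.

The precise form of Theorem A(3) is
$$\boxed{\ \operatorname{tr}(\hat e_0\,|\,\mathrm{Mult}_\eta)=\sum_{e\in\mathcal V}\frac{\mathrm e^{-i\mu_0(Y_e)}}{C(\hat e)}\,\big(\Delta_e(i\partial)^{-1}\operatorname{vol}_e\big)(\mu_0+0v).\ }\tag{7.1}$$

**Step 1: descent to $\mathfrak s$.** Since $\Phi$ is proper and $R$ acts properly on $M$, all stabilizers $R_{\Phi(x)}$ are compact. Lemma 3.1, applied to $G^e$, $H^e$ and $O^e$, then shows that $\nu_e$ is carried by regular elliptic orbits $\mathfrak o$ of $(R^e)^0$.

For a measure $\nu'=\int\beta_{\mathfrak o}\,dm(\mathfrak o)$ of this kind, define
$$\nu'^{\,\flat}=\int\sum_{\mu\in\mathfrak o\cap\mathfrak s^*}\operatorname{sgn}_e(\mu)\,\delta_\mu\;dm(\mathfrak o).$$
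Here $\operatorname{sgn}_e(\mu)$ compares the orientations of $\mathfrak r^e/\mathfrak s$ given by $\omega_\mu$ and $\omega_{\mu_0}$. Put $D_e=\nu_e^\flat$. It is tempered, by the proof of Lemma 3.3. Near $\mu_0$ it is the measure that defines $\operatorname{vol}_e$.

We use equivariant Thom forms. Let $V$ be a sum of $S$-planes with nonzero weights $\alpha$. On each plane choose a radial Schwartz function $b$ with $b(0)=1$, and complete $b\,\alpha(Y)$ to an equivariantly closed form by adding a 2-form. Let $u_V(Y)$ be the product of these forms. It is cohomologous to $\prod\alpha(Y)$. Two choices of $u_V$ differ by the differential of a rapidly decreasing form.

For a Hamiltonian $S$-manifold $M'$, a polynomial equivariant form $u$, and a test function $g$ on $\mathfrak s^*$, put
$$I(M',u,g)=\int_{M'}\mathrm e^{\omega/2\pi}\,(u(\partial)g)(\Phi_{\mathfrak s}).$$
We normalize the equivariant differential so that, by Stokes' theorem, this vanishes on exact forms, given compact support or rapid decay.

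Take $V_1=(\mathfrak r^e/\mathfrak s)^*$. A regular elliptic orbit meets $\mathfrak s^*$ transversally. Shrinking the support of $u_{V_1}$ and normalizing it by a constant, we get
$$I(\mathfrak o,u_{V_1},g)=\sum_{\mu\in\mathfrak o\cap\mathfrak s^*}\operatorname{sgn}_e(\mu)\,g(\mu).$$
Moment maps are Poisson maps. So on any Hamiltonian $(R^e)^0$-manifold the top degree part of the integrand is $(g^\sharp\circ\Phi)\beta$, for one and the same function $g^\sharp$ on $\mathfrak r^{e*}$. This function is a finite sum of polynomials times derivatives of $g$ and of the functions $b$. Consequently
$$\langle\nu'^{\,\flat},g\rangle=\langle\nu',g^\sharp\rangle,\qquad\langle D_e,g\rangle=I(M^e,c_eu_{V_1},g).\tag{7.2}$$

Choose $g$ and the functions $b$ with Fourier transforms supported near $0$. Then the same holds for $g^\sharp$. By Harish-Chandra [Va, Part I, §3], orbital integrals intertwine an invariant constant coefficient operator on $\mathfrak r^{e*}$ with its restriction to $\mathfrak s^*$. On these test functions the statement extends to convergent power series. So if $k$ is an invariant analytic function and $k\hat\nu'=\hat\nu_e$ near $0$, then $k|_{\mathfrak s}\,\widehat{\nu'^{\,\flat}}=\hat D_e$ near $0$.

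Now expand the left side of (5.1), using (K) for the discrete series of $\tilde R$. The multiplicities grow at most polynomially, since $\pi_f$ is trace class. The sign $\gamma_\mu(\hat e)/\gamma_{\mu_0}(\hat e)$ compares orientations on $(1-e)(\mathfrak r/\mathfrak t)$. Its product with $\operatorname{sgn}_e(\mu)$ is therefore the sign $\operatorname{sgn}(\mu)$ that compares orientations on $\mathfrak r/\mathfrak t$, which is independent of $e$. The double covers for different $\mu$ are identified, since all are pulled back from the double cover of the special linear group [Dx, §4]. For $\mu\in\mathfrak s^*$ put
$$m(\mu)=\operatorname{sgn}(\mu)\operatorname{tr}(\hat e_0\,|\,\mathrm{Mult}_{f+\mu}),\qquad\Xi(Y)=\sum_\mu m(\mu)\mathrm e^{i\mu(Y)}.$$
The sum runs over $\mu_0$ plus the weight lattice of $S$. We have proved that, for every $e\in e_0S$ and $Y$ near $0$,
$$C(\hat e)\,\Delta_e(Y)\,\Xi(Y_e+Y)=\hat D_e(Y).\tag{7.3}$$

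**Step 2: (7.3) holds on all of $\mathfrak s$.** Fix $Y_0\neq0$. Let $P_e$ be the product of the $\alpha_j$ with $\theta_j(e)=0$ and $\alpha_j(Y_0)\ne0$. We claim that $P_e\hat D_e$ is killed by a nonzero polynomial in $\partial_{Y_0}$.

The manifold $M^e$ lies in an affine space that is $S$-isomorphic to $\mathfrak s^*\oplus V_1\oplus(\mathfrak h^\perp)^e$. Let $V_2\subset(\mathfrak h^\perp)^e$ be the sum of the planes occurring in $P_e$. Take $g$ and $u_{V_1}$ compactly supported. By (7.2), the properness of $\Phi$, and Stokes' theorem,
$$\langle D_e,P_e(\partial)g\rangle=\pm I(M^e,c_eu_{V_1}u_{V_2},g).$$
Points of $M^e$ whose components in $V_1$ and $V_2$ vanish are fixed by $Y_0$. On the fixed set of $Y_0$ the function $\langle\Phi,Y_0\rangle$ is locally constant, so it takes finitely many values. Suppose that $\operatorname{supp}g$ avoids the corresponding hyperplanes. Then, by compactness, the integrand vanishes once the Thom forms have small enough support. So the tempered distribution $P_e(\partial)D_e$ is supported on finitely many hyperplanes $\langle\cdot,Y_0\rangle=\text{const}$. This proves the claim.

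For $e'=e\exp(sY_0)$, the product formula for $\Delta_e$ gives
$$(P_e\Delta_e)(sY_0+Y)=\pm(P_{e'}\Delta_{e'})(Y).$$
Multiply the difference of the two sides of (7.3) by $P_e$. By (7.3) at $e'$ and the claim, the result satisfies a constant coefficient ordinary differential equation in the direction $Y_0$ near each point $sY_0$. By compactness it satisfies one such equation near the whole segment $[0,Y_0]$. It vanishes near $0$, and hence near $Y_0$. Since $P_e(Y_0)\neq0$, (7.3) holds near $Y_0$.

Let $\mathsf B_e$ be the compactly supported measure with Fourier transform $\Delta_e$. It is a finite combination of translates of a box spline. We conclude that
$$D_e=C(\hat e)\sum_\mu m(\mu)\,\mathrm e^{i\mu(Y_e)}\,\mathsf B_e(\cdot-\mu).\tag{7.4}$$

**Step 3: deconvolution.** We need the following twisted Dahmen–Micchelli identity. For $x\in\mathcal L$,
$$\sum_{e\in\mathcal V}\mathrm e^{-ix(Y_e)}\big(\Delta_e(i\partial)^{-1}\mathsf B_e\big)(x+0v)=\begin{cases}1&x=0,\\0&x\ne0.\end{cases}\tag{7.5}$$
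It is trivial if $\mathcal E=0$. For $e_0=1$ it is the deconvolution theorem used in [DV]. In general we derive it as follows.

Put $\delta(Y)=\prod_j2\sin\frac12(\theta_j(e_0)+\alpha_j(Y))$ and $\alpha_0=\frac12\sum\alpha_j$. Expand
$$1/\delta=\sum_{x\in\alpha_0+\mathcal L}\mathcal P(x)\mathrm e^{ix}$$
in positive powers of the $\mathrm e^{i\alpha_j}$. Then $\mathcal P$ is a shifted, weighted vector partition function. Put $\delta_e(Y)=\delta(Y_e+Y)/\prod_{\theta_j(e)=0}\alpha_j(Y)$, which is a constant multiple of $\Delta_e$. Let $\mathsf T_e$ be the spline with Fourier transform $\prod_{\theta_j(e)=0}(\alpha_j+i0)^{-1}$. The residue formula of Szenes and Vergne [SV] states that
$$\mathcal P(x)=\sum_{e\in\mathcal V}\mathrm e^{-ix(Y_e)}\big(\delta_e(i\partial)^{-1}\mathsf T_e\big)(x+0v).$$
Indeed, their formula for a chamber holds on the sum of that chamber and $\sum[-\frac12,\frac12]\alpha_j$, hence on its closure. On the closure of the exterior of the cone spanned by the $\alpha_j$, the function $\mathcal P$ vanishes. Applying the finite difference operator $\delta(i\partial)$ to both sides gives (7.5).

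Substitute (7.4) in the right side of (7.1), and apply (7.5) with $x=\mu_0-\mu$. The result is $m(\mu_0)$. This proves (7.1).

Finally, suppose that $\eta\notin p(O)$. Since $\Phi$ is proper, its image is closed, so every $\operatorname{vol}_e$ vanishes near $\mu_0$. Formula (7.1) with $\hat e_0=1$ gives $\mathrm{Mult}_\eta=0$. All constituents of $\pi|_H$ are discrete series, so this proves Theorem A(2). ∎
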